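\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\vt}{\vartheta}
\newcommand{\bs}{\backslash}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
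\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}

\title[Cubic base change and tempered cusp forms on $G_2$]
{Cubic base change and the Fourier expansion of tempered cusp forms\\ on the exceptional group of type $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an elliptic Hecke eigen cusp form of weight $k$ and level one. We prove that the diagonal restrictions of the base changes of $f$ to the totally real cubic algebras are the Fourier coefficients of a quaternionic cusp form of weight $k$ on the split group $G_2$, with values in the elliptic cusp forms of weight $3k$. Its component along an eigenform $h$, when non-zero, is a Hecke eigenform with standard $L$-function $L(s,\Sym^2 f)L(s,f\times h)$. This gives tempered cusp forms on $G_2$ with a closed formula for every Fourier coefficient, including those indexed by cubic fields.
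\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

A concrete way to produce a cusp form on a reductive group is to write down its Fourier series and to prove that the series is automorphic. On tube domains, this is how the Ikeda lift \cite{Ik} and its analogue on $E_7$ \cite{KY1} are obtained. These lifts are CAP forms, so they are far from tempered.

The split group $G_2$ has no holomorphic forms, but its quaternionic modular forms have Fourier coefficients indexed by totally real cubic rings (\cite{GGS}, \cite{Po1}). Little is known about these coefficients for cuspidal eigenforms. Kim and Yamauchi \cite{KY} considered the CAP forms of Gan and Gurevich \cite{GG}. Assuming that the lift exists, they related its coefficients at the cubic algebras which are not fields to a form of half-integral weight, and they proposed to reach the cubic fields by cubic base change. For the CAP forms attached to dihedral newforms, Baki\'c, Horawa, Li-Huerta and Sweeting \cite{BHLS} found the absolute values of the coefficients at maximal orders. Pollack \cite{Po2,Po3} constructed cusp forms with computable coefficients as theta lifts from larger groups.

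In this paper we show that the cubic base change is itself a Fourier coefficient on $G_2$. We write down a Fourier series in terms of the Satake parameters of one elliptic eigenform and prove that it is automorphic. The resulting eigenforms are not CAP. They are tempered and endoscopic, and they are the analogues of Yoshida lifts.

We fix the notation needed for the statements; details are in Sections \ref{pre} and \ref{qmf}. Let $G$ be the split group of type $G_2$ over $\Z$, let $P=MN$ be its Heisenberg parabolic subgroup, and let $Z$ be the center of $N$. The characters of $N(\Q)\bs N(\A)$ are indexed by rational binary cubic forms $w=(a_1,a_2,a_3,a_4)$. Let $W(\Z)_+$ be the set of integral forms of positive discriminant. Each $w\in W(\Z)_+$ defines an order $A_w$ in a totally real \'etale cubic algebra. The constant term along $Z$ of a quaternionic cusp form $F$ of weight $k$ and level one is
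\[
F_Z(g)=\sum_{w\in W(\Z)_+}a_F(w)\W_w(g),\qquad g\in G(\R),
\]
where $\W_w$ is Pollack's Whittaker function. The numbers $a_F(w)$ determine $F$.

Let $k\ge 12$ be even and let $f=\sum a_f(n)q^n\in S_k(\SL_2(\Z))$ be a normalized Hecke eigenform. Write
\[
1-a_f(p)x+p^{k-1}x^2=(1-\lambda(p)x)(1-\lambda'(p)x),
\]
and extend $\lambda,\lambda'$ to completely multiplicative functions. Let $A$ be an order in a totally real \'etale cubic algebra $E$, and let $A^\vee$ be its dual for the trace form. For each divisor $n$ of the content $c(A)$, let $A_n$ be the order with $A=\Z+nA_n$. For totally positive $\nu\in A^\vee$, put
\begin{equation}\label{coef}
\begin{split}
b_f(A,\nu)&=\sum_{A\subset\Lambda\subset\nu^{-1}A^\vee}
\lambda([\Lambda:A])\,\lambda'([\nu^{-1}A^\vee:\Lambda]),\\
a_f(A,\nu)&=\sum_{n\mid c(A)}n^{2k-1}\,b_f(A_n,\nu).
\end{split}
\end{equation}
Here $\Lambda$ runs over $A$-modules, and an empty sum is zero. Define
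\[
R_A(\tau)=\sum_{\ell\ge1}c_\ell(A)q^\ell,\qquad
c_\ell(A)=\sum_{\nu\in A^\vee,\ \nu\gg0,\ \tr\nu=\ell}a_f(A,\nu).
\]
The last sum is finite. If $A=\cO_E$ is maximal, with different $\mathfrak d$, then $a_f(A,\nu)$ is the Hecke eigenvalue at $\nu\mathfrak d$ of the base change $f_E$ of $f$ to $E$. Thus
\[
R_{\cO_E}(\tau)=f_E(\tau,\tau,\tau).
\]
For example, $R_{\Z^3}=f^3$.

Let $S_\beta\simeq\SL_2$ be the subgroup attached to the long simple root, and let $B_\beta$ be its upper triangular subgroup.

\begin{thm}\label{main1}
For every $\ell\ge1$, the series
\[
F_{f,\ell}(g)=\sum_{\substack{w\in W(\Z)_+\\ a_1=0}}c_\ell(A_w)\W_w(g)
+\sum_{\gamma\in B_\beta(\Z)\bs S_\beta(\Z)}\
\sum_{\substack{w\in W(\Z)_+\\ a_1\ne0}}c_\ell(A_w)\W_w(\gamma g)
\]
converges absolutely on $G(\R)$ and defines a quaternionic cusp form of weight $k$ and level one. Its Fourier coefficient at $w$ is $c_\ell(A_w)$.
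\end{thm}

We write $\pi_f$ for the unitary automorphic representation attached to $f$.

\begin{thm}\label{main2}
Each $R_A$ belongs to $S_{3k}(\SL_2(\Z))$. For every normalized eigenform $h\in S_{3k}(\SL_2(\Z))$, there is a quaternionic cusp form $F_{f,h}$ of weight $k$ and level one such that
\[
a_{F_{f,h}}(w)=\frac{\langle R_{A_w},h\rangle}{\langle h,h\rangle},\qquad w\in W(\Z)_+,
\]
where $\langle\ ,\ \rangle$ is the Petersson product. We have $F_{f,\ell}=\sum_h a_h(\ell)F_{f,h}$. If $F_{f,h}\neq0$, then it is an eigenform for the spherical Hecke algebra at every prime, and its degree $7$ standard $L$-function is
\[
L(s,F_{f,h},\mathrm{St})=L(s,\Sym^2\pi_f)\,L(s,\pi_f\times\pi_h).
\]
In particular, all its Satake parameters are tempered.
\end{thm}

\begin{cor}\label{nonvan}
For every $f$, there are at least three eigenforms $h$ with $F_{f,h}\ne0$. If Maeda's conjecture holds in weight $3k$, then $F_{f,h}\neq0$ for all $f$ and $h$. This is the case for $k\le4000$.
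\end{cor}

\begin{remark}
By the trace formula, Dalal \cite{Da} described the quaternionic representations of level one in terms of the compact form of $G_2$ and pairs of elliptic eigenforms. So systems of Hecke eigenvalues of this shape are not new. What is new is the construction and the formula for the Fourier coefficients, about which the trace formula says nothing. We expect that $F_{f,h}$ is never zero, but we do not prove this for all $k$.
\end{remark}

\begin{remark}
The involution $\Lambda\mapsto\nu^{-1}\Lambda^\vee$, applied at one prime $p$, shows that \eqref{coef} is symmetric in $\lambda(p)$ and $\lambda'(p)$. Hence all Fourier coefficients of $F_{f,\ell}$ lie in the ring generated by the Hecke eigenvalues of $f$.
\end{remark}

The proof of Theorem \ref{main1} has three steps. First, we prove a converse theorem. A series of the shape considered in \cite{KY} is automorphic as soon as one Fourier--Jacobi coefficient along $Z$ is an eigenfunction of the Weyl element of $M$. Pollack \cite{Po4} proved a converse theorem for the larger quaternionic groups, which uses symmetries under two parabolic subgroups. Second, we show that this Weyl element acts as the Fourier transform on $3\times3$ Hermitian matrices. At a prime $p$ this comes from the minimal representation of the split group $E_6(\Q_p)$. At the real place it is a direct computation. The local models have the same form as those for the dual pair $G_2\times\mathrm{PU}_3$ in \cite{BHLS}. But they are split at every prime and compact at infinity, so they do not come from a global dual pair, and Poisson summation is not available. Third, we prove a substitute for Poisson summation from the modularity of $f$ and of its quadratic base changes. The cubic base change is needed only for Theorem \ref{main2}.

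The third step uses the orbital integrals of Jacquet and Rallis \cite{JR}. Its induction on the size of the matrices is a global version of the local arguments of W.~Zhang \cite{Zh1} and Beuzart-Plessis \cite{BP}. The idea that a fixed characteristic polynomial gives a Hilbert modular form appears in \cite{Zh2}.

The paper is arranged as follows. Sections \ref{pre} and \ref{qmf} fix coordinates on $G_2$ and $E_6$ and give integral formulas for $\W_w$. Section \ref{conv} contains the converse theorem, Section \ref{sum} the summation formula, and Section \ref{FJ} the local Fourier--Jacobi models. We prove Theorem \ref{main1} in Section \ref{pf1}, and Theorem \ref{main2} and Corollary \ref{nonvan} in Section \ref{pf2}.

\section{Preliminaries on the exceptional groups $G_2$ and $E_6$}\label{pre}

Let $\psi=\prod_v\psi_v$ be the character of $\Q\bs\A$ with $\psi_\infty(x)=e^{2\pi ix}$. We use the same notation $\psi_\infty(x)$ for complex $x$.

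Let $T\subset B$ be the maximal torus and the Borel subgroup of $G$. Let $\alpha$ be the short and $\beta$ the long simple root. For a root $\gamma$, let $X_\gamma$ be the root subgroup and let $S_\gamma\simeq\SL_2$ be generated by $X_{\pm\gamma}$. The maximal parabolic subgroups are $P=MN\supset S_\alpha$ and $Q=LU\supset S_\beta$. The centers of $N$ and $U$ are $Z=X_{3\alpha+2\beta}$ and $Z_U=X_{3\alpha+\beta}X_{3\alpha+2\beta}$.

\subsection{The Heisenberg parabolic subgroups}
Let $J$ be the algebra of $3\times3$ matrices. Write $X^\#$ for the adjugate of $X$, and put
\[
X\times Y=(X+Y)^\#-X^\#-Y^\#,\qquad (X,Y)=\tr(XY).
\]
Let $G_J$ be the split adjoint group of type $E_6$ attached to $J$ (see \cite{Po1}, \cite{MS}). It contains the dual pair $G\times\PGL_3$. For the action of $T$ on its Lie algebra, a long root space is a line and a short root space is a copy of $J$. The root spaces of $\g=\mathrm{Lie}(G)$ are obtained by restricting to scalar matrices.

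Let $M_JN_J$ be the Heisenberg parabolic subgroup of $G_J$. We have $\mathrm{Lie}(N_J)=W_J\oplus\Q e_0$, where $e_0$ spans $\mathrm{Lie}(Z)$ and
\[
W_J=\Q\oplus J\oplus J\oplus\Q
\]
is the sum of the root spaces for $\beta,\alpha+\beta,2\alpha+\beta,3\alpha+\beta$. We use the standard integral coordinates, in which
\begin{gather}
[\xi,\xi']=\langle\xi,\xi'\rangle e_0,\qquad
\langle\xi,\xi'\rangle=ad'-(b,c')+(c,b')-da',\label{symp}\\
[X,\xi]=(0,\ aX,\ b\times X,\ (c,X))\label{act}
\end{gather}
for $\xi=(a,b,c,d)$, $\xi'=(a',b',c',d')$, and $X\in J$ in the root space of $\alpha$. Put $e_1=(1,0,0,0)$, $e_4=(0,0,0,1)$, $x_\beta(x)=\exp(xe_1)$, and
\[
\xi(X)=\Ad(\exp X)e_1=(1,X,X^\#,\det X).
\]
We choose Weyl elements $w_\alpha\in S_\alpha(\Z)$ and $w_\beta\in S_\beta(\Z)$ whose adjoint actions satisfy
\begin{equation}\label{weyl}
\begin{gathered}
w_\alpha(a,b,c,d)=(-d,c,-b,a),\qquad w_\beta e_0=e_4,\qquad w_\beta e_4=-e_0,\\
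w_\beta(0,0,c,0)=(0,0,c,0),\qquad w_\beta(0,X,0,0)=-X.
\end{gathered}
\end{equation}
The sign in the last formula is found by applying $w_\beta$ to the relation $[(0,X,0,0),(0,0,c,0)]=-(X,c)e_0$.

The group $M\simeq\GL_2$ acts on $e_0$ by $\det$. For $m\in M$ put
\[
\xi\cdot m=\det(m)\Ad(m)^{-1}\xi,
\]
so that $\langle\xi,\Ad(m)\eta\rangle=\langle\xi\cdot m,\eta\rangle$. Let $W=W_J\cap\g$. As a representation of $M\times\PGL_3$,
\begin{equation}\label{split}
W_J=W\oplus(\Q^2\otimes J^0),
\end{equation}
where $J^0$ is the space of traceless matrices. The projection to $W$ is $\pr(a,b,c,d)=(a,\frac13\tr b,\frac13\tr c,d)$. For $w\in W(\Q)$, let $\psi_w$ be the character $\exp(\eta+ze_0)\mapsto\psi(\langle w,\eta\rangle)$ of $N(\A)$.

\subsection{Cubic rings}
To $w=(a_1,a_2,a_3,a_4)\in W$ we attach the form
\[
P_w(x,y)=r_0x^3+r_1x^2y+r_2xy^2+r_3y^3,\qquad (r_0,r_1,r_2,r_3)=(a_1,3a_2,3a_3,a_4).
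\]
Its discriminant $D(w)$ satisfies $D(w\cdot m)=\det(m)^2D(w)$. Let $E_w$ be the algebra with basis $1,\omega,\theta$ and
\begin{equation}\label{table}
\omega\theta=r_0r_3,\qquad\omega^2=r_1\omega+r_0\theta-r_0r_2,\qquad
\theta^2=r_2\theta+r_3\omega-r_1r_3.
\end{equation}
This basis has discriminant $D(w)$, and $\tr\omega=r_1$, $\tr\theta=r_2$. Let $W(\Z)$ be the set of $w$ with all $r_i\in\Z$. For such $w$ put $A_w=\Z+\Z\omega+\Z\theta$. The content of $A_w$ is $\gcd(r_i)$, and $(A_w)_n=A_{w/n}$ has basis $1,\omega/n,\theta/n$ (see \cite[Sections 4 and 5]{GGS}).

Let $\Omega\subset W_J$ be the cone of rank one elements, that is, the $M_J$-orbit of $e_1$. Its elements with $a\neq0$ are the $a\xi(X)$.

\begin{lem}\label{emb}
Let $\mathbb F$ be a field of characteristic zero and let $w\in W(\mathbb F)$ with $D(w)\ne0$. The elements $\xi=(a,b,c,d)\in\Omega(\mathbb F)$ with $\pr\xi=w$ correspond bijectively to the embeddings $i_\xi:E_w\to J(\mathbb F)$, by $i_\xi(\omega)=b$ and $i_\xi(\theta)=c$. For $m\in M(\mathbb F)$ there is an isomorphism $E_{w\cdot m}\simeq E_w$, compatible with extension of $\mathbb F$, under which $i_{\xi\cdot m}=i_\xi$ for all such $\xi$.
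\end{lem}

\begin{proof}
The equations $b^\#=ac$, $c^\#=db$ and $bc=cb=ad$ hold for $a\xi(X)$, hence on $\Omega$. Since $b^\#=b^2-\tr(b)b+\tr(b^\#)$, they give \eqref{table}. The homomorphism $i_\xi$ preserves traces, so it is the regular representation. All embeddings are conjugate under $\GL_3(\mathbb F)$. The fiber over $w$ is not empty, because we can move $w$ by $M(\mathbb F)$ to a form with $a_1=1$ and take a companion matrix for $X$. Finally, by \eqref{split}, $m$ replaces the traceless parts of $b,c$ by linear combinations which depend only on $m$. This gives the last claim.
\end{proof}

\section{Quaternionic modular forms and Whittaker functions}\label{qmf}

Let $K_\infty\subset G(\R)$ be the fixed group of the Chevalley involution, and write $\g_\R=\mathfrak k\oplus\mathfrak p$. Let $\fs\simeq\mathfrak{su}(2)$ be the ideal of $\mathfrak k$ attached to a long root, and let $\varpi:\g_\R\to\fs$ be the orthogonal projection for the Killing form $\cB$. We regard $\fs$ as a Euclidean $3$-space with $y\cdot y'=-\cB(y,y')$. Let $V_k\simeq\Sym^{2k}\C^2$ be the space of traceless symmetric $k$-tensors on $\fs_\C$.

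We have $\mathfrak p_\C\simeq\C^2\boxtimes\Sym^3\C^2$. So the right derivative along $\mathfrak p_\C$ of a $V_k$-valued function $F$ takes values in
\[
(\Sym^{2k+1}\C^2\oplus\Sym^{2k-1}\C^2)\boxtimes\Sym^3\C^2.
\]
Its second component is denoted by $\mathcal D_kF$.

\begin{Def}[\cite{Po1}]
A quaternionic modular form of weight $k$ and level one is a smooth function $F:G(\Q)\bs G(\A)/G(\widehat\Z)\to V_k$ of moderate growth such that $F(g\kappa)=\kappa^{-1}F(g)$ for $\kappa\in K_\infty$, and $\mathcal D_kF=0$.
\end{Def}

Such a form is determined by $F_Z$ (\cite[Lemma 8.5]{GGS}).

\subsection{The Whittaker function}
The circle $K_\infty\cap S_\alpha(\R)$ acts on $\mathfrak k\simeq\mathfrak{so}(2)\oplus\mathrm{Lie}(N(\R))$ with weights $0,0,\pm1,\pm3$. A short coroot pairs with a long root to $0$ or $\pm3$, so the weights on $\fs$ are $0,\pm3$. It follows that for $w\in W(\R)$,
\[
\varpi(w)\perp\varpi(e_0),\qquad\|\varpi(w)\|=c\,|P_w(1,i)|
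\]
with a constant $c>0$. Also $\|\varpi(e_0)\|=c$, because $w_\beta e_0=e_4$. If $D(w)>0$, then $P_w$ is a product of real linear forms, and therefore
\begin{equation}\label{lower}
|P_w(1,i)|\asymp\|w\|.
\end{equation}

Let $D(w)>0$ and $g\in G(\R)$. Put
\[
y=\varpi(\Ad(g)^{-1}w),\qquad y_0=\varpi(\Ad(g)^{-1}e_0),\qquad
\varrho=\|y^\perp\|/\|y_0\|,
\]
where $y^\perp$ is the component of $y$ orthogonal to $y_0$. If $g=nm\kappa\in N(\R)M(\R)K_\infty$, then $\varrho=|P_{w\cdot m}(1,i)|>0$. Let $r$ be the norm function on $\fs$. Since $r^{-1}$ is harmonic, its $k$-th derivative $\nabla^kr^{-1}$ takes values in $V_k$. We define
\begin{equation}\label{Wdef}
\begin{split}
\W_w(g)&=\int_\R(\nabla^kr^{-1})(y+zy_0)\,\psi_\infty(-z)\,dz\\
&=\nabla_y^k\Big(\frac2{\|y_0\|}\,\psi_\infty\Big(\frac{y\cdot y_0}{\|y_0\|^2}\Big)K_0(2\pi\varrho)\Big),
\end{split}
\end{equation}
where $K_0$ is the Bessel function. Kernels of this kind are used in \cite{Po2}.

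\begin{lem}\label{Wprop}
The function $\W_w$ is non-zero and $\mathcal D_k\W_w=0$. It satisfies
\[
\W_w(nmg\kappa)=\psi_w(n)|\det m|^{k+1}\kappa^{-1}\W_{w\cdot m}(g).
\]
For all large $A$, the function $\W_w$ and each of its right derivatives are $O(|\det m|^{k+1}\|w\cdot m\|^{-A})$ at $nm\kappa$, uniformly in $w$.
\end{lem}

\begin{proof}
The transformation law follows from the first line of \eqref{Wdef} by an affine change of $z$, since $\nabla^kr^{-1}$ is even and homogeneous of degree $-k-1$. The non-vanishing and the bounds follow from the second line and \eqref{lower}.

For $\eta\in\g_\R$, the derivative of $\varpi(\Ad(g)^{-1}\eta)$ in a direction $v\otimes t\in\C^2\boxtimes\Sym^3\C^2$ has the form $v\,v'\in\Sym^2\C^2=\fs_\C$, where $v'$ does not depend on $v$. So the derivative of the integrand is the contraction of $\nabla^{k+1}r^{-1}\in\Sym^{2k+2}\C^2$ with $v'$ and $v$. As a function of $v$, this is given by an element of $\Sym^{2k+1}\C^2$. Hence $\mathcal D_k\W_w=0$.
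\end{proof}

By \cite[Theorem 1.2.1]{Po1}, a solution of $\mathcal D_k\W=0$ of moderate growth with this behavior under $N(\R)$ and $K_\infty$ is unique up to a scalar. Since $M(\R)$ is transitive on the forms with $D(w)>0$, our $\W_w$ is Pollack's function for $\psi_w$, up to a non-zero constant independent of $w$.

We record an estimate. Let $\gamma\in S_\beta(\R)$ have bottom row of length $R\ge1$. Then $\gamma\in X_\beta(\R)\beta^\vee(R^{-1})K_\infty$, and
\[
w\cdot\beta^\vee(R^{-1})=(Ra_1,\ a_2,\ R^{-1}a_3,\ R^{-2}a_4).
\]
Hence there is $C>0$ such that, if $\gamma g=nm\kappa$, then $|\det m|\ll\|g\|^C$ and
\begin{equation}\label{est}
\|w\cdot m\|\gg\|g\|^{-C}\max(R|a_1|,R^{-2}\|w\|)\ge\|g\|^{-C}\big(|a_1|^3R\|w\|\big)^{1/4}.
\end{equation}

\subsection{A contour integral}\label{contour}
The next formula is a form of the Penrose transform (cf.\ \cite{GW}, \cite{NPV}). For $Y\in\g_\C$ with $\cB(Y,e_0)\neq0$, put
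\[
\epsilon_w(Y)=\cB(Y,e_0)^{-k-1}\psi_\infty\Big(\frac{\cB(Y,w)}{\cB(Y,e_0)}\Big).
\]
For $n\in N(\C)$ and $m\in S_\alpha(\C)$ we have
\begin{equation}\label{epseq}
\epsilon_w(\Ad(nm)Y)=\psi_w(n)\,\epsilon_{w\cdot m}(Y).
\end{equation}
Let $v_1,v_2,v_3$ be the oriented orthonormal basis of $\fs$ in which $v_1$ and $v_3$ are positive multiples of $y^\perp$ and $y_0$. Put $Y_t=i\cosh(t)v_1+\sinh(t)v_2+v_3$. This is a null vector of $\fs_\C$, so it lies in the minimal nilpotent orbit of $\g_\C$.

\begin{lem}\label{penrose}
There is a constant $c_k\neq0$ such that
\[
\W_w(g)=c_k\int_\R\epsilon_w(\Ad(g)Y_t)\,Y_t^{\otimes k}\,dt.
\]
Derivatives of any order in $w$ and $g$ may be taken under the integral sign as if the path $Y_t$ were fixed.
\end{lem}

\begin{proof}
The formula $2K_0(x)=\int_\R e^{-x\cosh t}dt$ shows that the function inside $\nabla_y^k$ in \eqref{Wdef} equals
\[
\int_\R(Y_t\cdot y_0)^{-1}\psi_\infty\Big(\frac{Y_t\cdot y}{Y_t\cdot y_0}\Big)dt.
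\]
The non-zero null vectors form the space $(\C^2-\{0\})/\pm1$, which carries the $\SO_3(\C)$-invariant form $u_1du_2-u_2du_1$. The path $Y_t$ is an orbit of a one-parameter subgroup. So a fixed multiple of this form pulls back to $dt$, for every oriented basis. The integrand is therefore a holomorphic, hence closed, $1$-form on an open subset of the projective conic. When the path moves with the parameters, its variation contributes only boundary terms at $t=\pm\infty$. These vanish because of the factor $e^{-2\pi\varrho\cosh t}$. The differentiated integrand has the same shape, so the argument can be repeated. Applying $\nabla_y^k$ gives the formula.
\end{proof}

\section{A converse theorem for $G_2$}\label{conv}

Let $F_w$, for $w\in W(\Q)$, be continuous functions on $G(\A)$ with values in a finite dimensional space. Put $F^{(j)}=\sum_{a_1=j}F_w$ for $j=0,1$, and
\begin{equation}\label{series}
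\begin{split}
F(g)&=F^{(0)}(g)+\sum_{\gamma\in X_\beta(\Q)\bs S_\beta(\Q)}F^{(1)}(\gamma g),\\
\Theta(g)&=\sum_{x\in\Q}F^{(1)}(w_\beta x_\beta(x)g).
\end{split}
\end{equation}
The first series has the shape of the expansion along $Z_U$ in \cite[Section 4.3]{KY}.

\begin{prop}\label{converse}
Assume the following.
\begin{enumerate}
\item $F_w=0$ if $D(w)=0$.
\item $F_w(ng)=\psi_w(n)F_w(g)$ for $n\in N(\A)$, and $F_w(\gamma g)=F_{w\cdot\gamma}(g)$ for $\gamma\in M(\Q)$.
\item The series for $F$, as a sum over $\gamma$ and $w$, converges absolutely and locally uniformly.
\item There is a constant $c$ with $\Theta(w_\alpha g)=c\,\Theta(g)$ for all $g$.
\end{enumerate}
Then $F$ is left invariant under $G(\Q)$, it is cuspidal, and $F_Z=\sum_wF_w$.
\end{prop}

\begin{proof}
All invariance below is on the left.

\emph{Step 1: invariance under $P(\Q)$.} Let $T^1\subset T$ be the kernel of $3\alpha+\beta$. Then $T(\Q)=T^1(\Q)\beta^\vee(\Q^\times)$. By (2), $F^{(1)}$ is invariant under $T^1(\Q)$, $X_\beta(\Q)$ and $U(\Q)$. Hence $F-F^{(0)}$ is invariant under $Q(\Q)$. The function $F^{(0)}$ is invariant under $B(\Q)$ and $Z_U(\A)$. So $F$ is invariant under $B(\Q)$. The Bruhat decomposition of $S_\beta$ gives
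\begin{equation}\label{alongZ}
F(g)=\sum_wF_w(g)+\sum_{t\in\Q^\times}\Theta(\beta^\vee(t)g).
\end{equation}
By \eqref{weyl}, the term indexed by $t$ transforms under $\exp(ze_0)$ by $\psi(tz)$. So \eqref{alongZ} is the Fourier expansion of $F$ along $Z$. In particular $F_Z=\sum_wF_w$, and $\Theta$ is invariant under $X_\alpha(\Q)$. By (4), $S_\alpha(\Q)$ preserves the space $\C\Theta$. As $\SL_2(\Q)$ is perfect, it fixes $\Theta$. Since $T$ normalizes $S_\alpha$, \eqref{alongZ} shows that $F$ is invariant under $S_\alpha(\Q)$, hence under $P(\Q)$.

\emph{Step 2: invariance under $w_\beta$.} Put
\[
\delta(g)=F(w_\beta g)-F(g)=F^{(0)}(w_\beta g)-F^{(0)}(g).
\]
This function is invariant under $U(\Q)$ and $Z_U(\A)$. Let $s=w_\alpha w_\beta$. Then $\delta(g)=F(sg)-F(g)$ and $s^6\in T(\Q)$, so
\begin{equation}\label{cocycle}
\sum_{j=0}^5\delta(s^jg)=0.
\end{equation}
The $j$-th term is invariant under $s^{-j}Z_U(\A)s^j$. These six groups correspond to the six pairs of adjacent long roots. For $j\ne0$ the pair contains one of
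\[
\gamma_1=\beta,\qquad\gamma_2=-\beta,\qquad\gamma_3=-3\alpha-\beta.
\]
Fix distinct primes $p_1,p_2,p_3$, and write $(d_x\phi)(g)=\phi(xg)-\phi(g)$. Operators $d_x$ at different primes commute. So \eqref{cocycle} gives
\begin{equation}\label{ddd}
d_{x_1}d_{x_2}d_{x_3}\delta=0
\end{equation}
for all $x_i\in X_{\gamma_i}(\Q_{p_i})$. By the invariance of $\delta$, we may conjugate $x_1,x_2,x_3$ by one element of $U(\Q)$. Since $U(\Q)$ is dense in $\prod_iU(\Q_{p_i})$, we may conjugate them independently by elements of $U(\Q_{p_i})$. When two of the $x_i$ are fixed, the values of the third for which \eqref{ddd} holds form a group. Hence \eqref{ddd} holds for all $x_i\in\Gamma_i$, where $\Gamma_i$ is generated by the $U(\Q_{p_i})$-conjugates of $X_{\gamma_i}(\Q_{p_i})$.

Each $\Gamma_i$ contains $X_{2\alpha+\beta}(\Q_{p_i})$. To see this, we omit the field from the notation. The group $\Gamma_1$ is normal in $X_\beta U$, and the quotient is generated by $X_\alpha$. So $\Gamma_1$ contains the commutator subgroup, which contains $X_{2\alpha+\beta}$. Conjugation by $w_\beta$ gives the claim for $\Gamma_2$. The group $\Gamma_3$ is normal in the group generated by $U$ and $X_{-3\alpha-\beta}$. The latter contains the Weyl element of $3\alpha+\beta$, which carries $2\alpha+\beta$ to $-\alpha$. So it contains $S_\alpha$, and then $S_\beta=w_\alpha S_{3\alpha+\beta}w_\alpha^{-1}$. Thus it is the simple group $G(\Q_{p_3})$, and $\Gamma_3=G(\Q_{p_3})$.

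By (1), every term of $F^{(0)}$ has $a_2\neq0$. Also $w_\beta$ commutes with $X_{2\alpha+\beta}$. So the Fourier expansion of $\delta$ along $X_{2\alpha+\beta}$ has the form $\delta=\sum_{S\in\Q^\times}\delta_S$, with no constant term. Taking the $x_i$ in $X_{2\alpha+\beta}$ in \eqref{ddd}, we get
\[
\prod_{i=1}^3\big(\psi_{p_i}(St_i)-1\big)\cdot\delta_S=0\qquad\text{for all }t_i\in\Q_{p_i}.
\]
Hence $\delta=0$. Since $P(\Q)$ and $w_\beta$ generate $G(\Q)$, the function $F$ is invariant under $G(\Q)$.

\emph{Step 3: cuspidality.} The constant term along $N$ is $F_w$ for $w=0$, which vanishes. The constant term along $Z_U$ is $F^{(0)}$, and its constant term along $X_{2\alpha+\beta}$ vanishes. So the constant term along $U$ is zero.
\end{proof}

\section{A summation formula for Hermitian matrices}\label{sum}

\subsection{Orbital integrals}
Let $\mu_p$ be the unramified character of $\Q_p^\times$ with $\mu_p(p)=\lambda(p)p^{-(k-1)/2}$. It is unitary by Deligne's theorem. For each place $v$ we define a quadratic algebra $C_v$ and a character $\chi_v$ of $C_v^\times$ by
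\[
C_p=\Q_p\times\Q_p,\quad\chi_p(s,t)=\mu_p(s/t),\qquad
C_\infty=\C,\quad\chi_\infty(z)=(\bar z/|z|)^{k-1}.
\]
The component of $\pi_f$ at $v$ is the dihedral representation attached to $(C_v,\chi_v)$.

Let $(u|u')$ be the standard Hermitian form on $C_v^d$. Let $U_{d,v}$ be its unitary group and $H_{d,v}$ the space of Hermitian matrices. At a prime $p$ we have $U_{d,p}=\GL_d(\Q_p)$ and $H_{d,p}=M_d(\Q_p)$. A vector $u\in C_p^d$ is then a pair $(u_1,u_2)$ of a column and a row, and
\[
(u|u)=u_2u_1,\qquad Xu=(Xu_1,u_2X),\qquad\sigma u=(\sigma u_1,u_2\sigma^{-1})
\]
for $X\in H_{d,p}$ and $\sigma\in U_{d,p}$. Haar measures give volume one to the standard maximal compact subgroups. We write $C_\A$, $H_{d,\A}$, $U_{d,\A}$ for the restricted products, and $\chi=\prod_v\chi_v$.

For $(X,u)\in H_{d,v}\times C_v^d$, put
\[
\Delta(X,u)=\det(u,Xu,\dots,X^{d-1}u)\in C_v.
\]
The \emph{invariant} of $(X,u)$ is the point $\mathbf a\in\Q_v^{2d}$ given by the characteristic polynomial of $X$ and the numbers $(X^ju|u)$ for $0\le j<d$. The norm of $\Delta(X,u)$ is $\det((X^{i+j}u|u))$. This is a polynomial $\partial(\mathbf a)$ with integer coefficients, independent of $v$. If $\partial(\mathbf a)\ne0$, the set of pairs with invariant $\mathbf a$ is empty or is one closed orbit with trivial stabilizer, because $\mathbf a$ determines the Hermitian form and $X$ in the basis $X^ju$. For a Schwartz function $\varphi$, put
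\[
O_v(\mathbf a,\varphi)=\int_{U_{d,v}}\varphi(\sigma X\sigma^{-1},\sigma u)\,
\chi_v(\Delta(\sigma X\sigma^{-1},\sigma u))\,d\sigma,
\]
and put $O_v(\mathbf a,\varphi)=0$ if there is no such pair. For $\varphi\in\cS(H_{d,\A}\times C_\A^d)$, let $O=\prod_vO_v$ and
\[
I_d(\varphi)=\sum_{\mathbf a\in\Q^{2d},\ \partial(\mathbf a)\neq0}O(\mathbf a,\varphi).
\]
Let $I_{d,\ell}$ be the part of the sum with $(u|u)=\ell$.

These sums converge absolutely and are tempered in $\varphi_\infty$. Indeed, after scaling we may assume that the finite part of $\varphi$ is supported on integral points. Then $\mathbf a$ is integral. Up to a constant, the integral at $p$ is bounded by the number of lattices between $\Z_p[X]u_1$ and the dual of $u_2\Z_p[X]$, which is at most $|\partial(\mathbf a)|_p^{-d}$. The real integral decreases rapidly in $\mathbf a$.

A complex Hermitian matrix with a cyclic vector has distinct real eigenvalues. So $\mathbf a$ contributes only if its characteristic polynomial $\mathsf P$ defines a totally real \'etale algebra $E=\Q[x]/(\mathsf P)$. We then write $\mathbf a=(\mathsf P,\nu)$, where $\nu\in E^\times$ is given by $(X^ju|u)=\tr(x^j\nu)$. We have $\partial(\mathbf a)=\mathrm{disc}(\mathsf P)\Nm(\nu)$, and a real pair with invariant $\mathbf a$ exists exactly when $\nu\gg0$.

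\subsection{A fixed characteristic polynomial}
Let $\GL_2(\A)^+$ be the group of elements with positive determinant at infinity. It acts on functions of $u\in C_\A^d$ by the Weil representation $\mathbf r=\otimes_v\mathbf r_v$ of \cite[Section 1]{JL}:
\begin{align*}
\mathbf r_v\Big(\begin{pmatrix}1&x\\0&1\end{pmatrix}\Big)\Phi(u)&=\psi_v(x(u|u))\Phi(u),\\
\mathbf r_v(\diag(t,1))\Phi(u)&=\chi_v(z_t)^d|t|_v^{d/2}\Phi(z_tu).
\end{align*}
Here $z_t=(t,1)$ at a prime and $z_t=\sqrt t$ at infinity. A Weyl element acts by a constant times the Fourier transform.

For $d\le3$ and $E$ as above, let $\pi_E$ be the base change of $\pi_f$ to $\GL_2(\A_E)$ (\cite{La}, \cite{JPSS}). It is cuspidal, since $f$ has level one and so is not dihedral. Its component above $v$ is the dihedral representation attached to $C_v\otimes E$ and $\chi_{E,v}=\chi_v\circ\Nm_{E/\Q}$.

\begin{lem}\label{hilbert}
Let $d\le3$ and fix $\mathsf P$ as above. The function
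\[
s\longmapsto\sum_{\nu\in E^\times}O((\mathsf P,\nu),\mathbf r(s)\varphi)
\]
on $\GL_2(\A)^+$ is the restriction of a smooth vector in the automorphic representation $\pi_E$. In particular, it is left invariant under $\SL_2(\Q)$.
\end{lem}

\begin{proof}
At each $v$, the matrices with characteristic polynomial $\mathsf P$ form one closed conjugacy class. Fix $X$ in it. We can choose a generator $u_0$ of the $C_v\otimes E$-module $C_v^d$ so that $(zu_0|zu_0)=\tr(z\bar z)$. The centralizer of $X$ is the group $\mathbb T_v$ of elements of $C_v\otimes E$ with $z\bar z=1$. The invariant of $(X,zu_0)$ is $(\mathsf P,z\bar z)$, and $\Delta(X,zu_0)=\Nm_{E/\Q}(z)\Delta(X,u_0)$.

Put $\Phi_\sigma(z)=\varphi_v(\sigma X\sigma^{-1},\sigma zu_0)$ and choose $z_\nu$ with $z_\nu\bar z_\nu=\nu$. Then $O_v((\mathsf P,\nu),\varphi_v)$ equals
\[
\int_{U_{d,v}/\mathbb T_v}\chi_v\big(\det(\sigma)\Delta(X,u_0)\big)
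\int_{\mathbb T_v}\Phi_\sigma(tz_\nu)\chi_{E,v}(tz_\nu)\,dt\,d\sigma.
\]
The inner integral is the one which defines the Whittaker model of the dihedral representation in \cite[Sections 1, 3 and 5]{JL}. That is, with $\mathbf r_v(s)\varphi_v$ in place of $\varphi_v$, it equals
\[
|\Nm\nu|_v^{-1/2}\,W_\sigma(\diag(\nu,1)s)
\]
for a Whittaker function $W_\sigma$ of $\pi_{E,v}$. At infinity, $W_\sigma$ is supported on the elements with totally positive determinant. The outer integral is over a compact set, and for almost all $p$ it gives the normalized spherical Whittaker function. By the product formula, the sum over $\nu$ is the Whittaker expansion of a vector in $\pi_E$.
\end{proof}

\subsection{Invariance under the Fourier transform}
Let $\cF_X$ be the Fourier transform in $X$, with kernel $\psi(-\tr(XX'))$.

\begin{prop}\label{poisson}
For $1\le d\le3$, there is a constant $c_d$ such that
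\[
I_{d,\ell}(\cF_X\varphi)=c_d\,I_{d,\ell}(\varphi)
\]
for all $\varphi$ and all $\ell\in\Q_{>0}$.
\end{prop}

\begin{proof}
We use induction on $d$, with $I_0$ the identity map of $\C$. Let $\mathbf e$ be the last basis vector. At each place, the vectors with $(u|u)=\ell$ form the orbit of $z_\ell\mathbf e$, and the stabilizer is $U_{d-1,v}$. Hence
\[
I_{d,\ell}(\varphi)=\chi(z_\ell)^d\int_{U_{d,\A}/U_{d-1,\A}}\chi(\det\sigma)\,I'(\varphi^\sigma)\,d\sigma,
\]
where $\varphi^\sigma(X)=\varphi(\sigma X\sigma^{-1},\sigma z_\ell\mathbf e)$. Here $I'(\phi)$ is the sum of the integrals of $\phi(X)\chi(\Delta(X,\mathbf e))$ over the $U_{d-1,\A}$-orbits of those $X$ for which $(X,\mathbf e)$ has a rational invariant with $\partial\neq0$. The integral over $\sigma$ has compact support, and $\varphi\mapsto\varphi^\sigma$ commutes with $\cF_X$. So it is enough to treat $I'$.

Write
\[
X=\begin{pmatrix}X_1&b\\ b^*&t\end{pmatrix},\qquad X_1\in H_{d-1,v},\quad b\in C_v^{d-1},\quad t\in\Q_v.
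\]
Then $\Delta(X,\mathbf e)=(-1)^{d-1}\Delta(X_1,b)$, and
\[
((x-X)^{-1}\mathbf e|\mathbf e)=\frac{\det(x-X_1)}{\det(x-X)}
=\frac1{x-t-((x-X_1)^{-1}b|b)}.
\]
So the rational invariants of $(X,\mathbf e)$ correspond bijectively to the pairs formed by $t\in\Q$ and a rational invariant of $(X_1,b)$, in a way independent of $v$. Therefore, with a sign depending only on $d$,
\[
I'(\phi)=\pm\sum_{t\in\Q}I_{d-1}\big(\phi(\cdot,\cdot,t)\big).
\]
We have
\[
\tr(XX')=\tr(X_1X_1')+(b|b')+(b'|b)+tt'.
\]
Thus $\cF_X$ is the composite of the Fourier transforms in $X_1$, in $b$ and in $t$. Each of these multiplies $I'$ by a constant. For $X_1$ this is the induction hypothesis, summed over $\ell$. For $b$ it is Lemma \ref{hilbert} in degree $d-1$, applied to a Weyl element and summed over $\mathsf P$. For $t$ it is ordinary Poisson summation.
\end{proof}

\section{Local Fourier--Jacobi models}\label{FJ}

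Write $H_v=H_{3,v}$, so that $H_p=J(\Q_p)$. Formula \eqref{symp} defines a Heisenberg group with underlying symplectic space $\Q_v\oplus H_v\oplus H_v\oplus\Q_v$. Let $\rho$ be its Schr\"odinger representation on $\cS(\Q_v\times H_v)$ with central character $\psi_v$:
\begin{align*}
\rho(\exp(a,b,0,0))\Psi(x,X)&=\Psi(x+a,X+b),\\
\rho(\exp(0,0,c,d))\Psi(x,X)&=\psi_v(xd-(X,c))\Psi(x,X).
\end{align*}
Let $\cF$ be the Fourier transform in $(x,X)$, with kernel $\psi_v(-xx'-(X,X'))$ and self-dual measure. By \eqref{weyl},
\begin{equation}\label{inter}
\cF\rho(n)\cF^{-1}=\rho(w_\alpha nw_\alpha^{-1}).
\end{equation}

\subsection{The non-archimedean case}
Let $\Pi_p$ be the minimal representation of $G_J(\Q_p)$. For a spherical Hecke operator $\cT$, let $\widehat\cT(t)$ be its eigenvalue on the unramified representation with Satake parameter $t$. We use the following known results.

\begin{thm}\label{minrep}
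\leavevmode
\begin{enumerate}
\item {\rm(\cite[Section 6]{MS}, \cite{KP})} Each $\vt\in\Pi_p$ defines a locally constant function $\xi\mapsto\vt(\xi)$ on $\Omega(\Q_p)$. This assignment is linear, factors through $(\Pi_p)_Z$, and maps the kernel of $(\Pi_p)_Z\to(\Pi_p)_{N_J}$ isomorphically onto $C_c^\infty(\Omega(\Q_p))$. For $\eta\in W_J(\Q_p)$, $m\in M(\Q_p)$ and $\sigma\in\PGL_3(\Q_p)$,
\begin{gather*}
(\exp(\eta)\vt)(\xi)=\psi_p(\langle\xi,\eta\rangle)\vt(\xi),\\
(m\vt)(\xi)=|\det m|_p^2\,\vt(\xi\cdot m),\qquad(\sigma\vt)(\xi)=\vt(\sigma^{-1}\xi).
\end{gather*}
A unipotent element $m\in M_J(\Q_p)$ acts by $(m\vt)(\xi)=\vt(\Ad(m)^{-1}\xi)$.
\item {\rm(\cite{KP})} For the normalized spherical vector $\vt_p^0$, the value $\vt_p^0(\xi)$ is the sum of $p^j$ over all $j\ge0$ such that $p^{-j}\xi$ is integral.
\item {\rm(\cite{SW})} Let $\cT$ be a spherical Hecke operator of $G(\Q_p)$. Let $\cT'$ be the one of $\PGL_3(\Q_p)$ such that $\widehat{\cT'}$ is the restriction of $\widehat\cT$ to $\SL_3(\C)\subset G_2(\C)$. Then $\cT\vt_p^0=\cT'\vt_p^0$.
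\end{enumerate}
\end{thm}

For $\vt\in\Pi_p$, put
\[
\Psi_\vt(x,X)=(w_\beta x_\beta(x)\vt)(\xi(X)).
\]

\begin{prop}\label{FJp}
The function $\Psi_\vt$ lies in $\cS(\Q_p\times H_p)$, and $\Psi_{w_\alpha\vt}=\cF\Psi_\vt$. For $\vt=\vt_p^0$ it is the characteristic function of $\Z_p\times M_3(\Z_p)$.
\end{prop}

\begin{proof}
By \eqref{weyl}, $\Psi_\vt(x,X)=(w_\beta\exp(x,X,0,0)\vt)(e_1)$. The functional $\vt\mapsto(w_\beta\vt)(e_1)$ transforms by $\psi_p(z)$ under the maximal abelian subgroup of $N_J(\Q_p)$ formed by the elements $\exp((0,0,c,d)+ze_0)$. The representation smoothly induced from this character is $\rho$. So $\vt\mapsto\Psi_\vt$ belongs to $\mathrm{Hom}_{N_J}(\Pi_p,\rho)$.

This space is one dimensional. Indeed, by Frobenius reciprocity and conjugation by $w_\beta$, it is the space of functionals on $(\Pi_p)_Z$ which transform under $\exp(0,0,c,d)$ by $\psi_p(d)$. By Theorem \ref{minrep}(1) and the exactness of twisted coinvariants, these are the distributions on the subset $\{a=1,\ b=0\}$ of $\Omega(\Q_p)$. This subset is the point $e_1$.

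By \eqref{inter}, the map $\vt\mapsto\cF^{-1}\Psi_{w_\alpha\vt}$ lies in the same space. So $\Psi_{w_\alpha\vt}=c\,\cF\Psi_\vt$ for a constant $c$. The function $\Psi_{\vt_p^0}$ is fixed by $N_J(\Z_p)$ and takes the value $1$ at the origin. So it is the stated characteristic function, and $c=1$.
\end{proof}

\subsection{The archimedean case}
Put $w(X)=\pr\xi(X)$, so that $P_{w(X)}(x,y)=\det(x+yX)$. For $X\in H_\infty$ this is a non-zero product of real linear forms. Hence \eqref{lower}, \eqref{Wdef} and Lemma \ref{penrose} apply to $w(X)$, even when $X$ has a repeated eigenvalue. For $g\in G(\R)$, put
\[
\Psi_g(x,X)=\W_{w(X)}(w_\beta x_\beta(x)g).
\]
Fix $u\in\C^3$, and put $\mathsf H(X)=\Delta(X,u)^{k-1}$.

\begin{prop}\label{FJinf}
The function $\Psi_g$ is a Schwartz function on $\R\times H_\infty$. There is a constant $c_\infty$, independent of $g$ and $u$, such that
\[
\mathsf H\Psi_{w_\alpha g}=c_\infty\,\cF(\mathsf H\Psi_g).
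\]
\end{prop}

\begin{proof}
\emph{Step 1: decay.} In \eqref{Wdef}, the vectors $y$ and $y_0$ are now polynomials in $(x,X)$, and $\|y_0\|$ is bounded below. We have $\|w(X)\|\gg1+\|X\|$. So \eqref{est}, with $R=\sqrt{1+x^2}$, gives
\[
\varrho\gg\big((1+|x|)(1+\|X\|)\big)^{1/4}
\]
locally uniformly in $g$. Hence $g\mapsto\Psi_g$ is a smooth map to the Schwartz space.

\emph{Step 2: two differential operators.} Let $E_+$ be the identity matrix in the root space of $\alpha$, and let $E_-=-\Ad(w_\alpha)E_+$. These generate $\mathrm{Lie}(S_\alpha)$. By \eqref{act} and \eqref{weyl}, they act by
\[
E_+(a,b,c,d)=(0,a,b\times1,\tr c),\qquad E_-(a,b,c,d)=(\tr b,c\times1,d,0).
\]
Let $\partial_b$ be the derivative in $X$ in the direction $b$. Then
\[
d\rho(a,b,c,d)=a\partial_x+\partial_b+2\pi i(xd-(X,c)).
\]
With $\partial_{ij}=\partial/\partial X_{ij}$, put $\square=\sum_{i<j}(\partial_{ii}\partial_{jj}-\partial_{ij}\partial_{ji})$ and
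\[
D_+=-x\partial_1+2\pi i\tr(X^\#),\qquad D_-=-\tr(X)\partial_x-\frac1{2\pi i}\square.
\]
Using $[\square,(X,c)]=\partial_{c\times1}$, one finds
\begin{equation}\label{comm}
[D_\pm,d\rho(\eta)]=d\rho(E_\pm\eta).
\end{equation}
The $D_\pm$ are skew-symmetric quadratic operators. They generate one-parameter groups $\exp(tD_\pm)$ in the metaplectic representation on the Schwartz space.

\emph{Step 3: a function killed by $D_\pm$.} For $x\neq0$, put
\[
\Xi(x,X)=x^{-k-1}\psi_\infty(\det X/x)\,\mathsf H(X).
\]
Fourier transforms of such cubic phases are studied in \cite{EKP}. We claim that $D_\pm\Xi=0$.

The polynomial $\Delta=\det(u,Xu,X^2u)$ satisfies
\[
\partial_1\Delta=0,\qquad\partial_X\Delta=3\Delta,\qquad\partial_{X^2}\Delta=2\tr(X)\Delta,
\]
the last by the Cayley--Hamilton theorem. Modulo scalar matrices, $X^\#\times1\equiv\tr(X)X-X^2$. Hence
\[
\partial_{X^\#\times1}\mathsf H=(k-1)\tr(X)\mathsf H.
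\]
Also $\square\mathsf H=0$. Indeed, $2\square=\partial_1^2-\sum_{i,j}\partial_{ij}\partial_{ji}$, so it is enough to see that $\mathsf H$ is harmonic. By unitary invariance we may take $u=\mathbf e$. In the block notation of Proposition \ref{poisson}, $\Delta=\det(b,X_1b)$. This does not involve $b^*$ or $t$. As a function of $X_1$, it is the trace pairing with a nilpotent matrix. So all its powers are harmonic.

Since $\partial_1\det X=\tr(X^\#)$, we get $D_+\Xi=0$. Put $t=2\pi i/x$. The identities $X^{\#\#}=\det(X)X$ and $\square\det X=2\tr X$ give
\[
\square\Xi=\tr(X)\big(t^2\det X+2t+(k-1)t\big)\Xi.
\]
On the other hand,
\[
-2\pi i\,\partial_x\Xi=\big(t^2\det X+(k+1)t\big)\Xi.
\]
Therefore $D_-\Xi=0$.

\emph{Step 4: equivariance.} For $Y$ in the minimal nilpotent orbit of $\g_\C$, put
\[
\Psi^Y(x,X)=\epsilon_{w(X)}\big(\Ad(w_\beta x_\beta(x))Y\big).
\]
This is holomorphic in $(Y,x,X)$ wherever it is defined. By \eqref{weyl} and \eqref{epseq},
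\[
\Psi^{\Ad(n)Y}=\rho(n)\Psi^Y\qquad(n\in N(\C)),
\]
where $\rho(n)$ is given by the same formulas as for real $n$. This operator translates $X$ only by scalar matrices, so it commutes with multiplication by $\mathsf H$.

Let $Y_0$ be the root vector for $-3\alpha-2\beta$ with $\cB(Y_0,e_0)=1$. It is fixed by $S_\alpha$. The $e_0$-components of $\Ad(w_\beta x_\beta(x))^{-1}e_0$ and $\Ad(w_\beta x_\beta(x))^{-1}w(X)$ are $x$ and $\det X$. So $\mathsf H\Psi^{Y_0}=\Xi$. For $Y=\Ad(n)Y_0$, formula \eqref{comm} and Step 3 now give
\[
\frac d{dt}\Big|_{t=0}\mathsf H\Psi^{\Ad(\exp tE_\pm)Y}
=[D_\pm,\rho(n)]\,\Xi=D_\pm(\mathsf H\Psi^Y).
\]
The multiples of such $Y$ are dense in the minimal orbit. So the two outer terms agree for every $Y$ in it. By Lemma \ref{penrose},
\[
\frac d{dt}\Big|_{t=0}\mathsf H\Psi_{\exp(tE_\pm)g}=D_\pm(\mathsf H\Psi_g)
\]
for all $g\in G(\R)$. By Step 1 this is a differential equation in the Schwartz space, and it gives
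\[
\mathsf H\Psi_{\exp(tE_\pm)g}=\exp(tD_\pm)(\mathsf H\Psi_g).
\]
Write $w_\alpha$ as a product of elements $\exp(tE_\pm)$. By \eqref{comm}, the corresponding product of operators $\exp(tD_\pm)$ satisfies \eqref{inter} in place of $\cF$. By the irreducibility of $\rho$, it is a constant multiple of $\cF$.
\end{proof}

\section{Construction of the lift: Proof of Theorem \ref{main1}}\label{pf1}

\subsection{Local Fourier coefficients}
Let $w\in W(\Q)$ with $D(w)>0$, and let $\nu\in E_w^\times$. Consider the pairs $(\xi,u)\in\Omega(\Q_p)\times C_p^3$ such that $\pr\xi=w$ and
\[
(i_\xi(x)u|u)=\tr(\nu x)\qquad(x\in E_w).
\]
By Lemma \ref{emb}, they form one closed $\GL_3(\Q_p)$-orbit with trivial stabilizer. For $\xi=(a,b,c,d)$, put $\Delta(\xi,u)=\det(u,bu,cu)\in C_p$. Its norm is $D(w)\Nm(\nu)$. For $\vt\in\Pi_p$ and $\Phi\in\cS(C_p^3)$, define
\[
O_p(w,\nu;\vt,\Phi)=\int_{\GL_3(\Q_p)}\vt(\sigma\xi)\,\Phi(\sigma u)\,\chi_p(\Delta(\sigma\xi,\sigma u))\,d\sigma.
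\]
The function $\vt(\xi)$ has bounded support, because $\vt$ is fixed by an open subgroup of $N_J(\Q_p)$. So the integrand has compact support.

By \eqref{split}, replacing $\xi$ by $\xi\cdot m$ multiplies $\Delta(\xi,u)$ by an element of $\Q_p^\times$, on which $\chi_p$ is trivial. So for $m\in M(\Q)$, with the identification of Lemma \ref{emb},
\begin{equation}\label{Meq}
O_p(w,\nu;m\vt,\Phi)=|\det m|_p^2\,O_p(w\cdot m,\nu;\vt,\Phi).
\end{equation}
Also $\Delta(\xi(X),u)=\Delta(X,u)$. So if $a_1=1$, and $\mathsf P$ is the characteristic polynomial of $\omega\in E_w$, then
\begin{equation}\label{monic}
O_p(w,\nu;\vt,\Phi)=O_p\big((\mathsf P,\nu),\ \vt(\xi(X))\Phi(u)\big).
\end{equation}
Let $\Phi_p^0$ be the characteristic function of the integral vectors in $C_p^3$.

\begin{lem}\label{unram}
Let $\nu\gg0$. The number
\[
(D(w)\Nm\nu)^{(k-1)/2}\prod_pO_p(w,\nu;\vt_p^0,\Phi_p^0)
\]
equals $a_f(A_w,\nu)$ if $w\in W(\Z)$ and $\nu\in A_w^\vee$, and it is zero otherwise.
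\end{lem}

\begin{proof}
If $\sigma\xi$ is integral, so is $w$. So let $w\in W(\Z)$ and $A=A_w$. Identify $\Q^3$ with $E_w$, and take for $i_\xi$ the regular representation, with $u_1=1$ and $u_2=\tr(\nu\,\cdot)$. The product of the integrals is a sum over the lattices $\Lambda=E_w\cap\sigma^{-1}\widehat\Z^3$.

The element $\sigma\xi$ is integral exactly when $\Lambda$ is an $A$-module. In that case, $\sigma u$ is integral exactly when $A\subset\Lambda\subset\nu^{-1}A^\vee$. The two components of $\Delta(\sigma\xi,\sigma u)$ have the same valuations as $[\Lambda:A]$ and $[\nu^{-1}A^\vee:\Lambda]$, and the product of these indices is $D(w)\Nm\nu$. So the characters $\chi_p$, together with the factor in front, contribute
\[
\lambda([\Lambda:A])\,\lambda'([\nu^{-1}A^\vee:\Lambda]).
\]
By Theorem \ref{minrep}(2), $\prod_p\vt_p^0(\sigma\xi)$ is the sum of those $n\mid c(A)$ for which $\Lambda$ is an $A_n$-module. For such $n$ we have $A_n\subset\Lambda\subset\nu^{-1}A_n^\vee$, and passing from $A$ to $A_n$ divides each index by $n^2$. Since $n\lambda(n^2)\lambda'(n^2)=n^{2k-1}$, we obtain \eqref{coef}.
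\end{proof}

\subsection{The global case}
Fix $\ell\ge1$. For $w\in W(\Q)$ with $D(w)>0$ and $g\in G(\A)$, put
\begin{equation}\label{Fw}
F_w(g)=\W_w(g_\infty)\sum_{\substack{\nu\in E_w,\ \nu\gg0\\ \tr\nu=\ell}}
(D(w)\Nm\nu)^{(k-1)/2}\prod_pO_p(w,\nu;g_p\vt_p^0,\Phi_p^0).
\end{equation}
Only $\nu$ in a lattice contribute, so the sum is finite. Put $F_w=0$ for all other $w$. We check the hypotheses of Proposition \ref{converse}. Condition (1) holds by definition.

\emph{Condition {\rm(2)}.} The behavior under $N(\A)$ follows from Lemma \ref{Wprop} and Theorem \ref{minrep}(1). Let $\gamma\in M(\Q)$ and $t=|\det\gamma|_\infty$. When we compare $F_w(\gamma g)$ with $F_{w\cdot\gamma}(g)$, the function $\W_w$ gives the factor $t^{k+1}$. The finite places give $t^{-2}$ by \eqref{Meq}, and the power of $D(w)$ gives $t^{1-k}$. The product is $1$.

\emph{Condition {\rm(3)}.} By (2), the second term of $F$ in \eqref{series} is the sum of $F_w(\gamma g)$ over $\gamma\in B_\beta(\Z)\bs S_\beta(\Z)$ and $a_1\ne0$. From \eqref{coef} we have $c_\ell(A_w)=O(\|w\|^C)$ for some $C$. Indeed, there are $O(\|w\|^2)$ elements $\nu$, and $\nu^{-1}A^\vee/A$ is a group with three generators and of order $O(D(w))$.

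Let the finite part of $g$ vary in a compact set. Then the finite parts of all the $\gamma g$ lie in finitely many sets $N(\A_{\rm fin})\,m\,G(\widehat\Z)$ with $m\in M(\Q)$. By \eqref{Meq} and Lemma \ref{unram}, the coefficient of $\W_w(\gamma g_\infty)$ is supported on a fixed lattice and is $O(\|w\|^C)$. By Lemma \ref{Wprop} and \eqref{est}, for every large $A$ there is $C'$ with
\[
\W_w(\gamma g_\infty)\ll\|g_\infty\|^{C'}(R\|w\|)^{-A}
\]
for $w$ in this lattice with $a_1\neq0$, where $R$ is the length of the bottom row of $\gamma$. The terms with $a_1=0$ satisfy the same bound with $\gamma=1$. This proves (3). The same bounds hold for right derivatives. So $F$ is smooth, has moderate growth, and satisfies $\mathcal D_kF=0$.

\emph{Condition {\rm(4)}.} Define a $V_k$-valued Schwartz function $\varphi_g=\otimes_v\varphi_{g,v}$ of $(x,X,u)\in\A\times H_{3,\A}\times C_\A^3$ by
\begin{align*}
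\varphi_{g,p}&=\Psi_{g_p\vt_p^0}(x,X)\,\Phi_p^0(u),\\
\varphi_{g,\infty}&=\Psi_{g_\infty}(x,X)\,\Delta(X,u)^{k-1}e^{2\pi(\ell-(u|u))}.
\end{align*}
The forms $w$ with $a_1=1$ and $D(w)>0$ correspond bijectively to the monic rational cubics $\mathsf P$ with distinct real roots. We have $\chi_\infty(\Delta)\Delta^{k-1}=|\Delta|^{k-1}$. So for $\nu\gg0$ of trace $\ell$,
\[
O_\infty\big((\mathsf P,\nu),\varphi_{g,\infty}(x,\cdot,\cdot)\big)
=(D(w)\Nm\nu)^{(k-1)/2}\,\W_w(w_\beta x_\beta(x)g_\infty).
\]
Together with \eqref{monic}, this gives
\[
\Theta(g)=\sum_{x\in\Q}I_{3,\ell}\big(\varphi_g(x,\cdot,\cdot)\big).
\]
By Propositions \ref{FJp} and \ref{FJinf}, $\varphi_{w_\alpha g}=c_\infty\cF\varphi_g$. Poisson summation in $x$ and Proposition \ref{poisson} in $X$ now give $\Theta(w_\alpha g)=c_\infty c_3\Theta(g)$.

By Proposition \ref{converse}, $F$ is a quaternionic cusp form of weight $k$ and level one, and $F_Z=\sum_wF_w$. By Lemma \ref{unram}, the restriction of $F_w$ to $G(\R)$ is $c_\ell(A_w)\W_w$ for $w\in W(\Z)_+$, and it is zero otherwise. So the restriction of $F$ to $G(\R)$ is $F_{f,\ell}$. This completes the proof of Theorem \ref{main1}. \qed

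\section{The standard $L$-function and the Arthur parameter: Proof of Theorem \ref{main2}}\label{pf2}

\subsection{The forms $R_A$}
Fix $w\in W(\Z)_+$. Choose $m\in M(\Q)$ such that $w\cdot m$ has $a_1=1$. By \eqref{Meq} and \eqref{monic}, the integrals $O_p(w,\nu;\vt,\Phi)$ become orbital integrals as in Section \ref{sum}, for a fixed $\mathsf P$. So Lemma \ref{hilbert} applies with $d=3$.

At infinity take $\Delta(X,u)^{k-1}e^{-2\pi(u|u)}$, times an invariant cut-off function of $X$. As a function of $u$, this is a holomorphic polynomial of degree $3(k-1)$ times the Gaussian, so it has weight $3k$ under $\SO(2)$. Its translate by $\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$ has orbital integral proportional to
\[
y^{3k/2}(D(w)\Nm\nu)^{(k-1)/2}q^{\tr\nu},\qquad q=e^{2\pi i(x+iy)}.
\]
At $p$ take $\vt_p^0$ and $\Phi_p^0$. The latter is fixed by $\GL_2(\Z_p)$. By Lemma \ref{unram}, the function in Lemma \ref{hilbert} is a non-zero multiple of the adelic lift of $R_{A_w}$. Hence $R_{A_w}\in S_{3k}(\SL_2(\Z))$.

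The functional $R\mapsto\langle R,h\rangle/\langle h,h\rangle$ on $S_{3k}(\SL_2(\Z))$ is a finite linear combination of Fourier coefficients. Let $F_{f,h}$ be the same combination of the $F_{f,\ell}$. It has the Fourier coefficients stated in Theorem \ref{main2}. Comparing Fourier coefficients gives $F_{f,\ell}=\sum_ha_h(\ell)F_{f,h}$.

\subsection{Hecke operators}
Fix a prime $p$ and write $\mu=\mu_p(p)$.

\begin{lem}\label{match}
Let $\cT$ be a spherical Hecke operator of $G(\Q_p)$. There is a spherical Hecke operator $\cT''$ of $\GL_2(\Q_p)$ such that
\[
O_p(w,\nu;\cT\vt_p^0,\Phi_p^0)=O_p(w,\nu;\vt_p^0,\mathbf r_p(\cT'')\Phi_p^0)
\]
for all $w$ and $\nu$, and
\[
\widehat{\cT''}(t,t^{-1})=\widehat\cT\big(\diag(\mu^{-1}t,\mu^{-1}t^{-1},\mu^2)\big).
\]
\end{lem}

\begin{proof}
Let $\cT'$ be as in Theorem \ref{minrep}(3), and lift it to a Hecke operator $\cT_1$ of $\GL_3(\Q_p)$. Put $(\sigma\Phi)(u)=\Phi(\sigma^{-1}u)$. A change of variables gives
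\[
O_p(w,\nu;\sigma\vt,\Phi)=\mu_p(\det\sigma)^2\,O_p(w,\nu;\vt,\sigma^{-1}\Phi).
\]
So the action of $\cT_1$ on $\vt_p^0$ may be replaced by the action on $\Phi_p^0$ of the operator $\cT_2$ with $\widehat{\cT_2}(t)=\widehat{\cT_1}(\mu^2t^{-1})$.

After the Fourier transform in $u_2$, the space $\cS(C_p^3)$ becomes the space of Schwartz functions $\phi$ on $3\times2$ matrices. There $\sigma\in\GL_3(\Q_p)$ and $s\in\GL_2(\Q_p)$ act by
\[
\phi(y)\longmapsto|\det\sigma|_p^{-1}\,\mu_p(\det s)^3|\det s|_p^{3/2}\,\phi(\sigma^{-1}ys).
\]
The matrices of rank two are dense. So a $\GL_3(\Z_p)$-invariant $\phi$ is determined by its values at the matrices whose last row is zero and whose upper block is in $\GL_2(\Q_p)$. By the Iwasawa decomposition, $\cT_2$ acts on these values through its normalized constant term for the Levi subgroup $\GL_2\times\GL_1$, and the factor $\GL_1$ acts trivially. Left and right convolution agree on bi-invariant functions on $\GL_2(\Q_p)$. Hence $\cT_2\Phi_p^0=\mathbf r_p(\cT'')\Phi_p^0$, where
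\[
\widehat{\cT''}(t_1,t_2)=\widehat{\cT_2}(\mu^3t_1^{-1},\mu^3t_2^{-1},1)
=\widehat{\cT_1}(\mu^{-1}t_1,\mu^{-1}t_2,\mu^2).
\]
If $t_1t_2=1$, the last argument lies in $\SL_3(\C)$, where $\widehat{\cT_1}=\widehat\cT$.
\end{proof}

Applying $\cT$ to $F_{f,\ell}$ replaces $\vt_p^0$ by $\cT\vt_p^0$ in \eqref{Fw}. By Lemma \ref{match} and the adelic description of $R_{A_w}$, the coefficient of $\cT F_{f,\ell}$ at $w$ is the $\ell$-th coefficient of $\cT''R_{A_w}$. Let $\{t_p,t_p^{-1}\}$ be the Satake parameter of $\pi_h$ at $p$. Taking the component along $h$, we obtain
\[
\cT F_{f,h}=\widehat\cT(s_p)F_{f,h},\qquad
s_p=\diag(\mu^{-1}t_p,\ \mu^{-1}t_p^{-1},\ \mu^2)\in\SL_3(\C).
\]
The standard representation of $G_2(\C)$ restricts to $\SL_3(\C)$ as $1\oplus\C^3\oplus(\C^3)^\vee$. So the eigenvalues of $s_p$ on it are
\[
1,\quad\mu^2,\quad\mu^{-2},\quad\mu t_p,\quad\mu t_p^{-1},\quad\mu^{-1}t_p,\quad\mu^{-1}t_p^{-1}.
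\]
They give the Euler factor of $L(s,\Sym^2\pi_f)L(s,\pi_f\times\pi_h)$ at $p$. They have absolute value one by Deligne's theorem. This proves Theorem \ref{main2}. \qed

\begin{remark}
The Satake parameters $s_p$ lie in the endoscopic subgroup $\SO_4(\C)=(\SL_2(\C)\times\SL_2(\C))/\{\pm1\}$ of $G_2(\C)$, with $\pi_f$ in the short root factor and $\pi_h$ in the long root factor. In the parameter of the Gan--Gurevich lift, the long root factor is occupied instead by Arthur's $\SL_2$ {\rm(}see \cite[Section 11]{KY}{\rm)}.
\end{remark}

\subsection{Non-vanishing: Proof of Corollary \ref{nonvan}}
Let $A=\Z[2\cos(2\pi/7)]$, the maximal order of discriminant $49$. If $\nu\in A^\vee$ is totally positive of trace one, then $\Nm(\nu\mathfrak d)\le49/27<2$, so $a_f(A,\nu)=1$. One such element is $\nu=(2-2\cos(2\pi/7))/7$. Hence $R_A$ vanishes to order exactly one at $q=0$. Moreover,
\[
R_{\Z\times\Z[(1+\sqrt5)/2]}=2q^2+\cdots,\qquad R_{\Z^3}=f^3=q^3+\cdots.
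\]
These three forms are linearly independent. They lie in the span of those $h$ for which $F_{f,h}\ne0$, so there are at least three such $h$.

Let $d=\dim S_{3k}(\SL_2(\Z))$, and let $\Q_f$ be the Hecke field of $f$. Maeda's conjecture implies that $\mathrm{Gal}(\overline\Q/\Q)$ acts on the $d$ normalized eigenforms through the full symmetric group. The image of $\mathrm{Gal}(\overline\Q/\Q_f)$ has index at most $\dim S_k(\SL_2(\Z))<d$. An intransitive subgroup has index at least $d$, so this image is transitive. It fixes $f^3$, so it preserves the non-empty set of eigenforms which occur in $f^3$. Therefore $\langle f^3,h\rangle\ne0$ for every $h$, and the coefficient of $F_{f,h}$ at $\Z^3$ is non-zero. Maeda's conjecture has been verified in all weights up to $12000$ in \cite{GM}. \qed

\end{document}
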